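\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate,mathrsfs,booktabs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example*}{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathscr P}
\newcommand{\Sl}{\mathscr S}
\newcommand{\Gal}{\mathscr G}
\newcommand{\Rib}{\mathrm{Rib}}
\newcommand{\slc}{\mathrm{sl}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\re}{\mathrm{Re}}
\newcommand{\im}{\mathrm{Im}}
\newcommand{\bw}{\mathbf w}
\newcommand{\ba}{\mathbf a}
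\newcommand{\bb}{\mathbf b}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\bom}{\boldsymbol\omega}
\newcommand{\bde}{\boldsymbol\delta}

\begin{document}

\title[Eigenspaces and periodic ribbons]{Eigenspaces and periodic ribbons in Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Springer's theory of regular elements is known to lift from a finite Coxeter group to its Artin group. Guided by Brou\'e's abelian defect conjecture, Digne and Michel predicted that it lifts for every maximal eigenspace, regular or not, twisted or not: the centralizer of a maximal root of $\bpi/\bpi_I$ among ribbons should be the braid group of the Lehrer--Springer reflection subquotient. We prove this conjecture, with no case analysis. We also show that the conjugacy classes of all such roots are indexed by the orbits on the poset of eigenspaces, and we determine every centralizer.

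The proof treats an arbitrary eigenspace as a regular eigenspace of a restricted arrangement. It then extends Springer's theory to all real simplicial arrangements by taking the first Fourier coefficient of a closed gallery.
\end{abstract}

\maketitle

\section{Main question and results}\label{Sec:Intro}

Let $(W,S)$ be a finite Coxeter system acting essentially on a Euclidean space $V_\RR$ with complexification $V$. Let $\phi$ be an isometry that stabilizes the fundamental chamber. Fix positive integers $k,d$ and put $\zeta=e^{2\pi ik/d}$. Write $V(g,\zeta)$ for the $\zeta$-eigenspace of $g$. Following Miller~\cite{Miller} and Koonin~\cite{Koonin}, consider the $W$-poset
\[E(W\phi,\zeta)=\{V(g,\zeta)\ :\ g\in W\phi\}.\]
The word \emph{maximal}, applied to an eigenspace, refers to inclusion. For a subspace $E$, let $E^\circ$ be the complement in $E$ of the reflecting hyperplanes that do not contain $E$. Let $W(E)=N_W(E)/Z_W(E)$ be its setwise stabilizer modulo its pointwise stabilizer.

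Let $B^+\subset B$ be the Artin monoid and group of $W$. We write braids in bold and their images in $W$ in plain type. For $I\subseteq S$, let $\mathbf I$ be the corresponding set of generators of $B$, let $B_I^+$ be the monoid they generate, and let $\bde_I$ lift the longest element of $W_I$. Put
\[\bpi_I=\bde_I^2,\qquad \bpi=\bpi_S,\qquad \bom_I=\bpi/\bpi_I .\]
A \emph{positive ribbon} from $I$ to $J$ is an element $\bb\in B^+$ that satisfies $\bb^{-1}\mathbf I\bb=\mathbf J$ and has no left divisor in $\mathbf I$. These form a set $\Rib^+(I,J)$. Composing positive ribbons and their inverses gives a groupoid, with morphism sets $\Rib(I,J)\subseteq B$.

A \emph{root} is a pair $(I,\bw)$ with $\bw\in\Rib^+(I,\phi I)$ and
\begin{equation}\label{Eq:Root}
(\bw\phi)^d=\bom_I^k\,\phi^d\qquad\text{in }B\rtimes\langle\phi\rangle .
\end{equation}
It is \emph{maximal} if there is no root $(J,\bv\bw)$ with $J\subsetneq I$ and $\bv\in B_I^+$. Roots $(I,\bw)$ and $(J,\bw')$ are \emph{conjugate} if $\bw'\phi=\ba^{-1}\bw\phi\,\ba$ for some $\ba\in\Rib(I,J)$. To a root we attach
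\begin{itemize}
\item the space $E(I,\bw)=X_I\cap V(w\phi,\zeta)$, where $X_I\subseteq V$ is the fixed space of $W_I$;
\item the monoid $B^+_\bw$ of all $\bb\in\Rib^+(I,I)$ that commute with $\bw\phi$, and the subgroup $B_\bw$ of $B$ that it generates.
\end{itemize}

\begin{example*}
Take $W=\mathfrak S_4$, $\phi=1$, $k=1$ and $d=2$. There are four orbits of $(-1)$-eigenspaces. Each comes from a root $(I,\bde_I^{-1}\bde_S)$, as in the following table.
\begin{center}
\begin{tabular}{llll}
\toprule
$I$ & $E=E(I,\bw)$ & $W(E)$ & $B_\bw$\\
\midrule
$\varnothing$ & $\{(a,b,-b,-a)\}$ & type $B_2$ & Artin group of type $B_2$\\
$\{s_2\}$ & $\{(a,0,0,-a)\}$ & $\ZZ/2$ & $\ZZ$\\
$\{s_1,s_3\}$ & $\{(a,a,-a,-a)\}$ & $\ZZ/2$ & $\ZZ$\\
$S$ & $0$ & $1$ & $1$\\
\bottomrule
\end{tabular}
\end{center}
Here the maximal eigenspace is \emph{regular}, meaning that it lies in no reflecting hyperplane. For $\mathfrak S_5$ and $d=3$, on the other hand, every $\zeta$-eigenvector has two zero coordinates, and the maximal roots have $|I|=1$.
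\end{example*}

Maximal roots label the Deligne--Lusztig varieties whose cohomology is expected to realize Brou\'e's conjecture for principal blocks, and $B^+_\bw$ acts on these varieties. The conjectures of~\cite[\S9]{DM14} begin by identifying the group that acts.

\begin{conjecture*}[Digne--Michel]
Let $k=1$ and let $(I,\bw)$ be a maximal root. Then $B_\bw$ is isomorphic to the braid group of the complex reflection group $N_W(W_Iw\phi)/W_I$.
\end{conjecture*}

The regular case $I=\varnothing$ goes back to Brou\'e and Michel~\cite{BM}. For $I=\varnothing$ and $\phi=1$ it was proved in type $A$ by Bessis, Digne and Michel~\cite{BDM}, in further types in~\cite{DM06}, and in all types by Bessis~\cite[Thm.~12.4]{Bessis}, whose argument uses the dual braid monoid. Garnier~\cite{Garnier} extended the untwisted regular statement to all complex reflection groups. The twisted regular statement is discussed in~\cite{BMM}. For $I\neq\varnothing$ we know only of the examples treated in~\cite{DM14}.

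Our first result proves the conjecture, and covers nonmaximal roots as well.

\begin{theorem}\label{Thm:Centralizer}
Let $(I,\bw)$ be a root and let $E=E(I,\bw)$. Then $E^\circ/W(E)$ is a $K(\pi,1)$ space with fundamental group $B_\bw$. If the root is maximal, then $W(E)=N_W(W_Iw\phi)/W_I$ is a reflection group on $E$, and $B_\bw$ is its braid group.
\end{theorem}

Our second result classifies the roots. Say that $(J,\by\phi(\bx))$ is a \emph{cyclic shift} of $(I,\bx\by)$ if $\bx\in\Rib^+(I,J)$ and $\by\in\Rib^+(J,\phi I)$.

\begin{theorem}\label{Thm:Classification}
The map $(I,\bw)\mapsto E(I,\bw)$ induces a bijection from the conjugacy classes of roots onto the $W$-orbits in $E(W\phi,\zeta)$. Maximal roots correspond to maximal eigenspaces, so all maximal roots are conjugate. Two conjugate roots are joined by a sequence of roots, each a cyclic shift of the one before.
\end{theorem}

The new point is that the eigenspace determines the conjugacy class. Digne and Michel~\cite{DM14} construct roots from eigenspaces, characterize the maximal ones, and relate conjugacy to cyclic shifts. We reprove those parts because they are short in our setting. For conjugacy when $I=\varnothing$, see~\cite{Bessis,HeNie}.

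We start from Miller's theorem~\cite[Thm.~1.2]{Miller} that the members of the eigenspace poset are the intersections of maximal eigenspaces with flats. It suggests studying an eigenspace inside the smallest flat $X$ that contains it, where it is regular. The arrangement induced on $X$ need not be a reflection arrangement, but it is simplicial. We therefore prove the following, where $E^\circ$ and $X^\circ$ are formed with respect to $\A$.

\begin{theorem}\label{Thm:Simplicial}
Let $\A$ be a real simplicial arrangement and $\tau$ a real linear map of finite order that preserves $\A$. Let $E=V(\tau,\zeta)$, let $X$ be the smallest complexified flat containing $E$, and let $x\in E^\circ$. Then $E^\circ$ is a $K(\pi,1)$ space, and $\pi_1(E^\circ,x)$ maps isomorphically onto the subgroup of $\pi_1(X^\circ,x)$ fixed by $\zeta^{-1}\tau$.
\end{theorem}

The method is as follows. As $t$ increases, the real part of $e^{it}x$ traces a closed gallery. The timed galleries of this shape, lifted to the universal cover, form a lattice, so finite groups have contractible fixed sets among them. Most of these galleries come from no vector $x$. However, the first Fourier coefficient of each one avoids all the hyperplanes, and this carries the fixed sets back to the complement.

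Several ingredients have precedents. Galleries built from real parts of eigenvectors appear in~\cite{BM,HeNie,DM14}. Bessis~\cite{BessisCyclic} studied periodic elements as fixed points of a rotation of a Garside nerve. The metric on a lattice with a flow is that of Haettel~\cite{Haettel}, and the term \emph{slicing} is borrowed from Bridgeland~\cite{Bridgeland}.

\tableofcontents

\section{Preliminaries}\label{Sec:Prelim}

Let $\alpha_s$ $(s\in S)$ be the inward unit normals of the fundamental chamber, and put $\Pi_I=\{\alpha_s:s\in I\}$. Let $C_I$ be the open face of the fundamental chamber that spans $X_I$. Then $V=X_I\oplus Y_I$, where $Y_I$ is the span of $\Pi_I$.

We use three standard facts. Every flat is $W$-conjugate to some $X_I$. Each point of $X_I^\circ$ has stabilizer $W_I$. If $g\in W\langle\phi\rangle$ carries $X_J$ to $X_I$, then exactly one element of $W_Ig$ carries $\Pi_J$ to $\Pi_I$. In particular,
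\[N_W(X_I)=W_I\rtimes N_I,\qquad N_I:=\{w\in W\ :\ w\Pi_I=\Pi_I\},\]
and $N_I$ acts freely on $X_I^\circ$.

The \emph{braid group} of a complex reflection group is the fundamental group of the quotient of its hyperplane complement. The next result is in~\cite{Springer,LS}; see also~\cite[Ch.~12]{LT}.

\begin{theorem}[Springer, Lehrer--Springer]\label{Thm:LS}
The maximal members of $E(W\phi,\zeta)$ form one $W$-orbit. If $E$ is one of them, then $W(E)$ is a reflection group on $E$, and $E^\circ$ is the complement of its reflecting hyperplanes.
\end{theorem}

Call a braid \emph{simple} if it is the positive lift of an element of $W$. For the following, see~\cite{Deligne}, \cite{Paris} and~\cite[\S5]{DM14}.

\begin{proposition}\label{Prop:Braids}\leavevmode
\begin{enumerate}[(i)]
\item Each element of $B^+$ is uniquely a product $\bx_1\cdots\bx_m$ of nontrivial simple braids such that every left descent of $x_{j+1}$ is a right descent of $x_j$.
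\item The positive ribbons form a category, which is generated by the simple ones.
\end{enumerate}
\end{proposition}

The simple ribbons from $I$ to $J$ are the lifts of the $x\in W$ with $x\Pi_J=\Pi_I$. Hence $b\Pi_J=\Pi_I$ for every $\bb\in\Rib(I,J)$. Also $\bb^{-1}\bom_I\bb=\bom_J$, since $\bpi$ is central and $\bb^{-1}\mathbf I\bb=\mathbf J$.

Now let $\A$ be a \emph{simplicial} arrangement in a nonzero real vector space $X_\RR$. This means that $\A$ is a finite set of linear hyperplanes whose chambers are simplicial cones. Let $M\subset X=X_\RR\otimes\CC$ be the complexified complement and $p:U\to M$ its universal cover.

The \emph{tubes} $T_C=C+iX_\RR$ over the chambers $C$ are disjoint convex open subsets of $M$. They serve as base points for the fundamental groupoid $\Gal$ of $M$. For chambers $C,D$, let $u(C,D)\in\Gal$ be the class of the path
\begin{equation}\label{Eq:Path}
t\longmapsto(1-t)a+ta'+i\,t(1-t)(a-a')\qquad(0\le t\le1),
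\end{equation}
where $a\in C$ and $a'\in D$. If $\alpha$ is a real linear form defining a hyperplane of $\A$, then along this path $\arg\alpha$ increases by $\pi$ when the hyperplane separates $C$ from $D$, and is otherwise unchanged overall. Products of the $u(C,D)$ are called \emph{positive}.

Let $\PP$ be the set of \emph{lifted tubes}, that is, of components of the sets $p^{-1}(T_C)$. Write $P\le Q$ if the paths from $P$ to $Q$ project to a positive morphism. If $P$ lies over $C$, let $\Delta P$ be the lifted tube reached from $P$ along $u(C,-C)$. After a choice of $P_0\in\PP$ over a chamber $C_0$, the set $\PP$ is identified with the set of morphisms of $\Gal$ that start at $C_0$. We need the following results of~\cite{Deligne}; see also~\cite{Salvetti} for (i).

\begin{theorem}[Deligne]\label{Thm:Deligne}\leavevmode
\begin{enumerate}[(i)]
\item The groupoid $\Gal$ is presented by the generators $u(C,D)$ and the relations $u(C,D)u(D,D')=u(C,D')$, one for each triple such that no hyperplane separates $D$ from both $C$ and $D'$.
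\item The relation $\le$ makes $\PP$ a lattice.
\item For any $P,Q\in\PP$ one has $Q\le\Delta^jP$ for all large $j$.
\end{enumerate}
\end{theorem}

Let $R_t$ be the flow on $U$ that lifts multiplication by $e^{it}$. Any lift to $U$ of a real linear symmetry of $\A$ commutes with this flow. Since the symmetry permutes the paths~\eqref{Eq:Path}, the lift acts on $\PP$ by a lattice automorphism.

\begin{lemma}\label{Lem:Rotation}
Let $x\in U$. For $t$ outside a discrete set, $R_tx$ lies in a lifted tube, and this tube is a nondecreasing function of $t$. Moreover $R_\pi P=\Delta P$ for all $P\in\PP$.
\end{lemma}

\begin{proof}
Each function $\re(e^{it}\alpha(p(x)))$ has a discrete zero set. It is enough to look at one exceptional time, say $t=0$. Write $p(x)=f+iy$. For small $\epsilon>0$, the real part of $e^{it}p(x)$ passes from the chamber $C$ of $a=f+\epsilon y$ to the chamber $D$ of $a'=f-\epsilon y$.

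Let $O$ be the set of $v\in X$ such that, for each form $\alpha$ of the arrangement,
\[\alpha(\re\,v)\,\alpha(f)>0\ \text{ if }\alpha(f)\ne0,\qquad \alpha(\im\,v)\,\alpha(y)>0\ \text{ if }\alpha(f)=0 .\]
This is a convex open subset of $M$. It contains $e^{it}p(x)$ for small $|t|$, and it contains the interior of the path~\eqref{Eq:Path} from $a$ to $a'$. Both paths run inside $O$ from the convex set $O\cap T_C$ to the convex set $O\cap T_D$. So both represent $u(C,D)$, and the lifted tube increases.

For the last claim, apply this to $e^{it}a$ with $a\in C$ and $0\le t\le\pi$. Its only exceptional time is $\pi/2$, when it passes from $T_C$ to $T_{-C}$.
\end{proof}

\section{General reductions}\label{Sec:Reductions}

In this section we translate eigenspaces and ribbons into the geometry of a restricted arrangement. The first lemma is the form of Miller's theorem~\cite[Thm.~1.2]{Miller} that we need; see~\cite{Koonin} for cosets. We include a short proof.

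\begin{lemma}\label{Lem:Flat}
If $g\in W\phi$ stabilizes $X_I$, then $X_I\cap V(g,\zeta)\in E(W\phi,\zeta)$.
\end{lemma}

\begin{proof}
For $v\in W_I$, the map $vg$ preserves $Y_I$ and agrees with $g$ on $X_I$. So it suffices to find $v$ such that $\zeta$ is not an eigenvalue of $vg$ on $Y_I$.

Let $r=|I|$. If every $s\in I$ negates an element $\eta\in\bigwedge^jY_I$, then $\alpha_s\wedge\eta=0$ for all $s\in I$, so either $\eta=0$ or $j=r$. Thus $|W_I|^{-1}\sum_v\det(v)\,v$ acts as zero on $\bigwedge^jY_I$ for $j<r$, and as the identity for $j=r$. Expanding the characteristic polynomial into traces on exterior powers gives
\[\frac1{|W_I|}\sum_{v\in W_I}\det(v)\det(\zeta-vg\mid Y_I)=(-1)^r\det(g\mid Y_I)\neq0 .\]
Some term on the left is therefore nonzero.
\end{proof}

Fix $I\neq S$. The reflection arrangement restricts to a simplicial arrangement on $X=X_I$, because the chambers of the restriction are faces of simplicial cones. We use the notation of \S\ref{Sec:Prelim} for this restriction. Thus $M=X_I^\circ$, and we take $P_0$ over $C_I$. The following dictionary is essentially known; compare~\cite{Paris,GHLY}.

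\begin{proposition}\label{Prop:Dictionary}
There is a bijection between $\PP$ and $\bigcup_J\Rib(I,J)$, sending $P_0$ to $1$, with the following properties.
\begin{enumerate}[(i)]
\item An element $\ba\in\Rib(I,J)$ lies over the chamber $aC_J$.
\item For $\ba\in\Rib(I,J)$ and $\ba'\in\Rib(I,J')$, one has $\ba\le\ba'$ if and only if $\ba^{-1}\ba'\in\Rib^+(J,J')$.
\item $\Delta^2\ba=\bom_I\ba$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D$ be a chamber of the restriction. It is a face of exactly one chamber $w_DC_\varnothing$ of $W$ on the positive side of all of $\Pi_I$. Then $D=w_DC_{J(D)}$ for a unique $J(D)\subseteq S$, and $w_D\Pi_{J(D)}=\Pi_I$. Conversely, every pair $(w,J)$ with $w\Pi_J=\Pi_I$ arises in this way, from $D=wC_J$.

A reflecting hyperplane separates $w_DC_\varnothing$ from $w_{D'}C_\varnothing$ exactly when it separates $D$ from $D'$. So lengths add in each relation of Theorem~\ref{Thm:Deligne}(i), and there is a functor $F:\Gal\to B$ that sends $u(D,D')$ to the simple lift of $w_D^{-1}w_{D'}$.

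By the first paragraph, $F$ matches the generators leaving $D$ with the simple ribbons leaving $J(D)$, and likewise for those arriving. By Proposition~\ref{Prop:Braids}(ii), it maps $\PP$ onto $\bigcup_J\Rib(I,J)$, and it maps the positive morphisms leaving $D$ onto the positive ribbons leaving $J(D)$. Property (i) is clear.

The deck transformation $\Delta^2=R_{2\pi}$ is precomposition with $u(C_I,-C_I)u(-C_I,C_I)$. Since $w_{-C_I}=\delta_I\delta_S$, the image of this loop under $F$ is $\bde_I^{-1}\bde_S\cdot\bde_S\bde_I^{-1}=\bom_I$. This gives (iii).

It remains to show that $F$ is injective on $\PP$, for then (ii) follows. By (iii) and Theorem~\ref{Thm:Deligne}(iii), we need only consider positive morphisms
\[u(D_0,D_1)\cdots u(D_{m-1},D_m),\qquad D_0=C_I .\]
Suppose that, for some $0<j<m$, a wall of $D_j$ separates it from $D_{j+1}$ but not from $D_{j-1}$. Replacing $D_j$ by its neighbor across that wall does not change the morphism, and moves one crossing to an earlier factor. After finitely many such moves none is possible. Any trivial factors then occur at the end, and we delete them.

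Put $x_j=w_{D_{j-1}}^{-1}w_{D_j}$, and let $s$ be a left descent of $x_{j+1}$. The wall of $w_{D_j}C_\varnothing$ of type $s$ separates $D_j$ from $D_{j+1}$. Hence $s\notin J(D_j)$, and this wall restricts to a wall of $D_j$. As no move is possible, it also separates $D_j$ from $D_{j-1}$. So $s$ is a right descent of $x_j$. Thus $\bx_1\cdots\bx_m$ is the normal form of Proposition~\ref{Prop:Braids}(i). It determines the $w_{D_j}$, hence the $D_j$, hence the morphism.
\end{proof}

Let $\widehat\Rib(I)$ be the subgroup $\bigcup_j\Rib(I,\phi^jI)\phi^j$ of $B\rtimes\langle\phi\rangle$. It centralizes $\bom_I$.

\begin{proposition}\label{Prop:Action}
The group $\widehat\Rib(I)$ acts on $U$. An element $\bb\phi^j$ acts as a lift of $b\phi^j|_X$, and acts on $\PP$ by $\ba\mapsto\bb\phi^j(\ba)$. Moreover:
\begin{enumerate}[(i)]
\item If $g\in W\phi^j$ and $g\Pi_I=\Pi_I$, then every lift of $g|_X$ is the action of an element of $\widehat\Rib(I)$ with image $g$.
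\item $\Rib(I,I)$ acts freely on $U$, as the group of all lifts of elements of $N_I$.
\item $\bom_I$ acts as $R_{2\pi}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g\in W\phi^j$ satisfy $g\Pi_I=\Pi_I$. Then $w_{gD}=gw_D\phi^{-j}$ for every chamber $D$, so $F(g\gamma)=\phi^j(F(\gamma))$ for $\gamma\in\Gal$. The lifted tubes over $gC_I$ are the $\bb\in\Rib(I,\phi^jI)$ with $b\phi^j=g$. Let $\bb\phi^j$ act as the lift of $g|_X$ that sends $P_0$ to $\bb$. This lift sends $\ba$ to $\bb\phi^j(\ba)$.

A lift is determined by the linear map it covers and by the image of $P_0$. Hence we have an action, and (i) and (iii) hold. For (ii), suppose that $\bb\in\Rib(I,I)$ fixes a point of $U$. Then $b=1$, since $N_I$ acts freely on $M$. So $\bb$ is a deck transformation with a fixed point. It therefore fixes $P_0$, and $\bb=1$.
\end{proof}

\section{Slicings and the proof of Theorem~\ref{Thm:Simplicial}}\label{Sec:Slicings}

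Here $\A$ is any simplicial arrangement. Let $\Gamma$ be a finite group of real linear symmetries of $\A$. Let $G$ be the group of homeomorphisms $gR_r$ of $U$, where $r\in\RR$ and $g$ lifts an element of $\Gamma$. It acts on $M$ through linear maps. All three main theorems rest on the following.

\begin{theorem}\label{Thm:Fixed}
For every finite subgroup $K$ of $G$, the fixed set $U^K$ is nonempty and contractible.
\end{theorem}

We prove it by comparing $U$ with a space in which meets and joins can be taken.

\begin{definition}
A \emph{slicing} is a nondecreasing right-continuous step function $\varphi:\RR\to\PP$, with a discrete set of jumps, such that $\varphi(t+\pi)=\Delta\varphi(t)$ for all $t$. Let $\Sl$ be the set of slicings.
\end{definition}

By Lemma~\ref{Lem:Rotation}, each $x\in U$ gives a slicing $\slc(x)$, whose value at a nonexceptional time $t$ is the lifted tube containing $R_tx$. Since $\Delta$ is a lattice automorphism, $\Sl$ is a lattice under pointwise meet and join.

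Let $G$ act on $\Sl$ by $(gR_r\varphi)(t)=g\varphi(t+r)$. This is well defined. Indeed, if $gR_r$ is the identity of $U$, then $e^{ir}$ is real, so $r=j\pi$ for an integer $j$ and $g$ acts on $\PP$ as $\Delta^{-j}$. The action is by lattice automorphisms, and $\varphi\le R_r\varphi$ for $r\ge0$. Define
\[\dist(\varphi,\psi)=\min\{r\ge0\ :\ \varphi\le R_r\psi\ \text{ and }\ \psi\le R_r\varphi\}.\]
The set on the right is nonempty by Theorem~\ref{Thm:Deligne}(iii), and it has a minimum by right continuity. So $\dist$ is a $G$-invariant metric.

\begin{lemma}\label{Lem:Contract}
For every finite subgroup $K$ of $G$, the space $\Sl^K$ is nonempty and contractible.
\end{lemma}

\begin{proof}
The join $\psi$ of a $K$-orbit lies in $\Sl^K$. For $\varphi\in\Sl^K$ and $0\le\lambda\le1$, put
\[\kappa(\varphi,\lambda)=(\varphi\wedge R_r\psi)\vee R_{-r}\psi,\qquad r=\lambda\,\dist(\varphi,\psi).\]
This slicing is fixed by $K$, because $K$ commutes with the flow. It equals $\psi$ at $\lambda=0$ and $\varphi$ at $\lambda=1$. Directly from the definition of the metric,
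\[\dist(\varphi_1\wedge\varphi_2,\psi_1\wedge\psi_2)\le\max_j\dist(\varphi_j,\psi_j),\qquad \dist(R_r\psi,R_{r'}\psi)\le|r-r'| ,\]
and the first inequality also holds for joins. So $\kappa$ is continuous.
\end{proof}

\begin{lemma}\label{Lem:Slice}
The map $\slc:U\to\Sl$ is continuous and $G$-equivariant.
\end{lemma}

\begin{proof}
Equivariance is immediate. Given $x$ and $\epsilon>0$, choose nonexceptional times $t_0<\dots<t_m=t_0+\pi$ for $x$, with gaps less than $\epsilon$. Lifted tubes are open. So for $x'$ near $x$, the slicings $\slc(x)$ and $\slc(x')$ agree at every $t_j$, and hence on every $t_j+\pi\ZZ$. These points meet each interval $[t,t+\epsilon]$. By monotonicity, $\dist(\slc(x),\slc(x'))\le\epsilon$.
\end{proof}

The main step is a map in the other direction. Choose a $\Gamma$-invariant inner product on $X_\RR$. For $P\in\PP$ over the chamber $C$, let $c(P)\in C$ be the sum of the unit vectors along the extreme rays of $C$. Then $c$ is equivariant for lifts of elements of $\Gamma$, and $c(\Delta P)=-c(P)$. For $\varphi\in\Sl$, define
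\begin{equation}\label{Eq:Fourier}
z(\varphi)=\int_0^{2\pi}e^{-it}\,c(\varphi(t))\,dt\ \in X .
\end{equation}

\begin{proposition}\label{Prop:Fourier}
Formula~\eqref{Eq:Fourier} defines a continuous $G$-equivariant map $z:\Sl\to M$. For every $x\in U$, the line segment from $p(x)$ to $z(\slc(x))$ lies in $M$.
\end{proposition}

\begin{proof}
The integrand has period $2\pi$, so $z(R_r\varphi)=e^{ir}z(\varphi)$. Equivariance follows. If $\dist(\varphi,\psi)\le\epsilon$, then $\psi(t)=\varphi(t)$ unless $t$ is within $\epsilon$ of a jump of $\varphi$. As $c$ takes finitely many values, $z$ is continuous.

Let $\alpha$ be a real form defining a hyperplane of $\A$, and let $\theta:U\to\RR$ be a continuous argument of $\alpha\circ p$. On a lifted tube $P$ one has $|\theta-n(P)\pi|<\pi/2$ for a unique integer $n(P)$. The sign of $\alpha(c(P))$ is $(-1)^{n(P)}$. By the remark after~\eqref{Eq:Path}, the function $n$ is nondecreasing on $\PP$, and $n(\Delta P)=n(P)+1$.

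So $n\circ\varphi$ is a nondecreasing integer-valued function that gains exactly $1$ over each interval of length $\pi$. Its jumps therefore form a single coset of $\pi\ZZ$, and each has size $1$. Hence there is $t_\alpha$, unique modulo $2\pi$, such that $\alpha(c(\varphi(t)))$ has the sign of $\cos(t-t_\alpha)$ for almost all $t$. It follows that
\begin{equation}\label{Eq:Positive}
\re\big(e^{it_\alpha}\alpha(z(\varphi))\big)=\int_0^{2\pi}\cos(t-t_\alpha)\,\alpha(c(\varphi(t)))\,dt>0 .
\end{equation}
Thus $z(\varphi)\in M$.

If $\varphi=\slc(x)$, then $\alpha(c(\varphi(t)))$ has the sign of $\re(e^{it}\alpha(p(x)))$ for almost all $t$. So $e^{it_\alpha}\alpha(p(x))$ is a positive real number. Together with~\eqref{Eq:Positive}, this shows that $\re(e^{it_\alpha}\alpha)$ is positive on the whole segment.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{Thm:Fixed}}]
The segments of Proposition~\ref{Prop:Fourier} give a $G$-equivariant homotopy from $p$ to $z\circ\slc$. Lift it to a homotopy $h_\lambda:U\to U$ with $h_0$ the identity. By uniqueness of path lifting, each $h_\lambda$ is $G$-equivariant.

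The space $\Sl$ is contractible, by Lemma~\ref{Lem:Contract} with $K=1$. So $z$ lifts to a map $\tilde z:\Sl\to U$. Choose the lift so that $\tilde z\circ\slc$ and $h_1$ agree at one point. They then agree everywhere, as $U$ is connected. For $g\in G$, the maps $g^{-1}\tilde zg$ and $\tilde z$ are lifts of $z$ that agree on $\slc(U)$. Since $\Sl$ is connected, they are equal. So $\tilde z$ is equivariant.

Passing to fixed sets, we get maps
\[U^K\xrightarrow{\ \slc\ }\Sl^K\xrightarrow{\ \tilde z\ }U^K\]
whose composite is homotopic to the identity of $U^K$. The middle space is nonempty and contractible, so $U^K$ is too.
\end{proof}

\begin{corollary}\label{Cor:Cover}
Let $\sigma\in G$ have finite order, and let $E\subseteq X$ be the fixed space of the linear map that it covers.
\begin{enumerate}[(i)]
\item The set $E\cap M$ is nonempty, and $U^\sigma$ is a contractible component of $p^{-1}(E\cap M)$.
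\item Let $N\le\Gamma$ act freely on $M$, let $L$ be the group of all lifts of its elements, and suppose that $\sigma$ normalizes $L$. Let $N_E$ be the stabilizer of $E$ in $N$. Then $U^\sigma\to(E\cap M)/N_E$ is a universal covering, with deck group the centralizer of $\sigma$ in $L$.
\end{enumerate}
\end{corollary}

\begin{proof}
On $p^{-1}(E\cap M)$ the map $\sigma$ covers the identity, so its fixed set $U^\sigma$ is open and closed there. Theorem~\ref{Thm:Fixed} now gives (i). As $E\cap M$ is connected, the map in (ii) is a covering with contractible total space.

An element of $L$ that commutes with $\sigma$ preserves $U^\sigma$, and so covers an element of $N_E$. Conversely, two points $x,x'\in U^\sigma$ with the same image satisfy $x'=lx$ for some $l\in L$. The commutator $l^{-1}\sigma l\sigma^{-1}$ lies in $L$ and fixes $x$. It is trivial, because $L$ acts freely.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{Thm:Simplicial}}]
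We may assume $E\neq0$. The flat $X$ is $\tau$-stable, the restriction of $\A$ to it is simplicial, and $E^\circ=E\cap X^\circ$. Work with this restriction and with $\Gamma=\langle\tau|_X\rangle$.

Let $\sigma\in G$ be the lift of $\zeta^{-1}\tau$ that fixes a chosen point over $x$. Some positive power of $\sigma$ is a deck transformation with a fixed point, so $\sigma$ has finite order. Conjugation by $\sigma$ on the deck group is the automorphism of $\pi_1(X^\circ,x)$ induced by $\zeta^{-1}\tau$. Apply Corollary~\ref{Cor:Cover} with $N=1$.
\end{proof}

\section{Proof of Theorem~\ref{Thm:Classification}}\label{Sec:Classification}

The only positive ribbon leaving $S$ is $1$. So the only root with $I=S$ is $(S,1)$. Its space is $0$, which is an eigenspace by Lemma~\ref{Lem:Flat}, and all the groups attached to it are trivial. Whenever $U$ is mentioned below we assume $I\ne S$. We then use the notation of \S\ref{Sec:Reductions}, and take for $\Gamma$ the image of $\widehat\Rib(I)$ in $\mathrm{GL}(X_\RR)$.

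For $\rho=\bb\phi$ with $\bb\in\Rib(I,\phi I)$, put $E(\rho)=X_I\cap V(b\phi,\zeta)$. Call $\rho$ \emph{periodic} if $\rho^d\bom_I^{-k}$ has finite order. By~\eqref{Eq:Root}, the element $\bw\phi$ is periodic for every root $(I,\bw)$. Conjugation by $\ba\in\Rib(I,J)$ preserves periodicity, and
\begin{equation}\label{Eq:Conj}
E(\ba^{-1}\rho\,\ba)=a^{-1}E(\rho).
\end{equation}

\begin{proposition}\label{Prop:Periodic}
Let $\rho$ be periodic, and put $E=E(\rho)$ and $\sigma=\rho R_{-2\pi k/d}\in G$.
\begin{enumerate}[(i)]
\item $E\in E(W\phi,\zeta)$, the smallest flat containing $E$ is $X_I$, and $Z_W(E)=W_I$.
\item $U^\sigma$ is a contractible component of $p^{-1}(E^\circ)$.
\item $U^\sigma\to E^\circ/W(E)$ is a universal covering, with deck group the centralizer of $\rho$ in $\Rib(I,I)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{Prop:Action}(iii), $\sigma^d$ is the action of $\rho^d\bom_I^{-k}$. So $\sigma$ has finite order. It covers $\zeta^{-1}b\phi|_X$, whose fixed space is $E$. By Corollary~\ref{Cor:Cover}(i), $E$ meets $X_I^\circ$, so $E^\circ=E\cap M$. With Lemma~\ref{Lem:Flat}, this gives (i) and (ii).

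By (i) we have $W_I\le N_W(E)\le W_I\rtimes N_I$, so $W(E)$ is the stabilizer of $E$ in $N_I$. The group $\Rib(I,I)$ is normalized by $\rho$, acts faithfully, and commutes with the flow. Hence its elements commute with $\sigma$ exactly when they commute with $\rho$. Now (iii) is Corollary~\ref{Cor:Cover}(ii) with $N=N_I$.
\end{proof}

The roots conjugate to a given element can be read off from $\PP$. For any $\rho\in\Rib(I,\phi I)\phi$, let
\[\PP_\rho=\{P\in\PP\ :\ P\le\rho P\ \text{ and }\ \rho^dP=\Delta^{2k}P\}.\]
This set is closed under meets and stable under $\rho$ and $\Delta$.

\begin{lemma}\label{Lem:Criterion}
Let $\ba\in\Rib(I,J)$, and define $\bw$ by $\bw\phi=\ba^{-1}\rho\,\ba$. Then $(J,\bw)$ is a root if and only if $\ba\in\PP_\rho$.
\end{lemma}

\begin{proof}
In $\PP$, the image of $\ba$ under $\rho^j$ is the braid $\ba(\bw\phi)^j\phi^{-j}$. Also $\Delta^{2k}\ba=\bom_I^k\ba=\ba\bom_J^k$. By Proposition~\ref{Prop:Dictionary}(ii), the two conditions defining $\PP_\rho$ say that $\bw$ is a positive ribbon and that~\eqref{Eq:Root} holds with $J$ in place of $I$.
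\end{proof}

\begin{proposition}\label{Prop:Bijection}
The map $(I,\bw)\mapsto E(I,\bw)$ induces a bijection from conjugacy classes of roots to $W$-orbits in $E(W\phi,\zeta)$.
\end{proposition}

\begin{proof}
It is well defined by~\eqref{Eq:Conj} and Proposition~\ref{Prop:Periodic}(i).

\smallskip
\noindent{\sf Surjectivity.} Let $E=V(g,\zeta)\neq0$ with $g\in W\phi$. After conjugating, assume that the smallest flat containing $E$ is $X_I$. This flat is $g$-stable. Let $g'\in W_Ig$ be the element that preserves $\Pi_I$. It agrees with $g$ on $X_I$, so $E=X_I\cap V(g',\zeta)$.

Choose $x\in U$ over a point of $E^\circ$. After applying the flow, we may assume that $x$ lies in a lifted tube $P$. Since $g'p(x)=\zeta p(x)$, Proposition~\ref{Prop:Action}(i) gives $\rho\in\Rib(I,\phi I)\phi$, with image $g'$, such that $\rho x=R_{2\pi k/d}\,x$. Then $P\le\rho P$ by Lemma~\ref{Lem:Rotation}. Also $\rho^dx=R_{2\pi k}x$, so $\rho^dP=\Delta^{2k}P$. By Lemma~\ref{Lem:Criterion} and~\eqref{Eq:Conj}, there is a root whose space is $W$-conjugate to $E(\rho)=E$.

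\smallskip
\noindent{\sf Injectivity.} Let $\rho$ and $\rho'$ come from roots at $I$ and $J$, and suppose that $E(\rho)=aE(\rho')$ with $a\in W$. Then $aX_J=X_I$ by Proposition~\ref{Prop:Periodic}(i). Multiplying $a$ on the left by an element of $W_I$, we may assume that $a\Pi_J=\Pi_I$. Then $a$ lifts to a simple ribbon $\ba$. Replace $\rho'$ by $\ba\rho'\ba^{-1}$. Now $\rho$ and $\rho'$ are periodic elements at $I$ with the same space $E$.

Let $\sigma,\sigma'$ be the corresponding elements of $G$. Both $U^\sigma$ and $U^{\sigma'}$ are components of $p^{-1}(E^\circ)$. The deck group of $p$ lies in $\Rib(I,I)$ and permutes these components transitively. So after conjugating $\rho'$ by a deck transformation, we have $U^\sigma=U^{\sigma'}$. The element $\rho'\rho^{-1}\in\Rib(I,I)$ acts as $\sigma'\sigma^{-1}$, and therefore has a fixed point. By Proposition~\ref{Prop:Action}(ii), $\rho'=\rho$.
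\end{proof}

The order relation of the eigenspace poset also lifts, as factorization of roots.

\begin{proposition}\label{Prop:Order}
Let $(I,\bw)$ be a root with space $E$. Up to $W_I$-conjugacy, the members of $E(W\phi,\zeta)$ that contain $E$ are exactly the spaces of the roots $(J,\bv\bw)$ with $J\subseteq I$ and $\bv\in B_I^+$. Such a space equals $E$ if and only if $J=I$.
\end{proposition}

\begin{proof}
Let $(J,\bv\bw)$ be such a root, with space $E'$. Since $vw\phi$ agrees with $w\phi$ on $X_I\subseteq X_J$, we have $E'\cap X_I=E$. By Proposition~\ref{Prop:Periodic}(i), $E'\subseteq X_I$ exactly when $J=I$.

Conversely, let $E'=V(g,\zeta)\supseteq E$ with $g\in W\phi$. The element $g(w\phi)^{-1}$ fixes $E$ pointwise, so $g\in W_Iw\phi$. Let $\psi$ be the restriction of $w\phi$ to $Y_I$; it permutes $\Pi_I$. Then $E'=E\oplus E''$, where $E''\subseteq Y_I$ belongs to $E(W_I\psi,\zeta)$. Proposition~\ref{Prop:Bijection} for $(W_I,\psi)$ gives a root $(J,\bv)$ of that system whose space is $W_I$-conjugate to $E''$.

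Conjugation by $\bw\phi$ acts on $B_I^+$ as $\psi$. So $\bv\bw\phi$ normalizes $\mathbf J$, and
\[(\bv\bw\phi)^d=\bv\,\psi(\bv)\cdots\psi^{d-1}(\bv)\,(\bw\phi)^d=(\bpi_I/\bpi_J)^k\,\bom_I^k\,\phi^d=\bom_J^k\,\phi^d .\]
In particular $\bv\bw$ is a left divisor of the positive ribbon $\bom_J^k\in\Rib^+(J,J)$, so it has no left divisor in $\mathbf J$. Thus $(J,\bv\bw)$ is a root. Its space is the sum of $E$ and the space of $(J,\bv)$, and so is $W_I$-conjugate to $E'$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{Thm:Classification}}]
The bijection is Proposition~\ref{Prop:Bijection}. By Proposition~\ref{Prop:Order}, a root is maximal if and only if its eigenspace is. The maximal eigenspaces form one orbit by Theorem~\ref{Thm:LS}.

Finally, let $\rho$ come from a root at $I$, so that $P_0\in\PP_\rho$. By Lemma~\ref{Lem:Criterion}, any conjugate root is given by some $Q\in\PP_\rho$. Replacing $Q$ by $\Delta^{2j}Q$ does not change that root, so we may assume $P_0\le Q$. Put $P_j=Q\wedge\rho^jP_0\in\PP_\rho$. Then
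\[P_j\le P_{j+1}\le\rho Q\wedge\rho^{j+1}P_0=\rho P_j .\]
Moreover $P_j=Q$ for large $j$, because $\rho^dP_0=\Delta^{2k}P_0$. Let $\bx$ be the positive ribbon from $P_j$ to $P_{j+1}$, and $\by$ the one from $P_{j+1}$ to $\rho P_j$. The positive ribbon from $\rho P_j$ to $\rho P_{j+1}$ is $\phi(\bx)$. So the roots given by $P_j$ and $P_{j+1}$ have braids $\bx\by$ and $\by\phi(\bx)$.
\end{proof}

\section{Proof of Theorem~\ref{Thm:Centralizer}}\label{Sec:Centralizer}

Let $(I,\bw)$ be a root with $I\ne S$, and put $E=E(I,\bw)$. Let $Z$ be the centralizer of $\bw\phi$ in $\Rib(I,I)$. By Proposition~\ref{Prop:Periodic}, the space $E^\circ/W(E)$ has a contractible universal cover with deck group $Z$.

Clearly $B_\bw\le Z$ and $\bom_I\in B_\bw^+$. If $\bb\in Z$, then $\bom_I^j\bb$ is a positive ribbon for large $j$, by Proposition~\ref{Prop:Dictionary} and Theorem~\ref{Thm:Deligne}(iii). It then lies in $B^+_\bw$. Hence $Z=B_\bw$, which proves the first assertion.

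Suppose now that the root is maximal. By Theorem~\ref{Thm:Classification}, $E$ is a maximal eigenspace. By Theorem~\ref{Thm:LS}, $W(E)$ is a reflection group on $E$ with hyperplane complement $E^\circ$. So $\pi_1(E^\circ/W(E))$ is its braid group.

Since $Z_W(E)=W_I$, the elements of $W\phi$ that act as $\zeta$ on $E$ form the coset $W_Iw\phi$. By maximality, each of them has $\zeta$-eigenspace exactly $E$. The coset and the space therefore determine one another, so $N_W(E)=N_W(W_Iw\phi)$. Hence $W(E)=N_W(W_Iw\phi)/W_I$. \qed

\begin{remark}
The isomorphism is compatible with the maps of both groups onto $W(E)$. It sends $\bom_I$ to the full twist $t\mapsto e^{2\pi it}x$. Both facts follow from Proposition~\ref{Prop:Action}.
\end{remark}

\section{Consequences for Deligne--Lusztig varieties and for type $A$}\label{Sec:Consequences}

Let $\mathbf G$ be a connected reductive group with a Frobenius map $\mathrm{Fr}$ that acts as $\phi$ on its Weyl group $W$. Digne and Michel~\cite[\S7]{DM14} attach to a root a variety $\mathbf X(I,\bw\phi)$ with an action of $\mathbf G^{\mathrm{Fr}}$. They show that each cyclic shift gives an equivariant morphism that is an equivalence of \'etale sites, and that $B_\bw^+$ acts by such morphisms. By \S\ref{Sec:Centralizer}, $B_\bw$ is obtained from $B_\bw^+$ by inverting the central element $\bom_I$. Theorems~\ref{Thm:Centralizer} and~\ref{Thm:Classification} therefore give the following.

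\begin{corollary}
Up to isomorphism, the graded $\mathbf G^{\mathrm{Fr}}$-module $H^*_c(\mathbf X(I,\bw\phi),\overline{\mathbb Q}_\ell)$ depends only on $k$, $d$ and the $W$-orbit of $E=E(I,\bw)$. It carries a commuting action of $\pi_1(E^\circ/W(E))$. For a maximal root, this is an action of the braid group of $W(E)$.
\end{corollary}

The remaining conjectures of~\cite[\S9]{DM14} concern the cohomology itself. They predict, among other things, that this action factors through a cyclotomic Hecke algebra. We do not prove them here; see~\cite{BDR,Eteve} for progress on the cohomological side.

In type $A$, Miller's balanced partitions~\cite[\S9]{Miller} make both main theorems explicit.

\begin{corollary}
Let $W=\mathfrak S_n$ and $\phi=1$, and suppose that $d>1$ is prime to $k$. The conjugacy classes of roots correspond to the integer partitions $\lambda$ with $d|\lambda|\le n$. If $\lambda$ has parts $\lambda_1,\dots,\lambda_r$, then $B_\bw$ is the fundamental group of the space of configurations of $r$ distinct points of $\CC^\times$, the $j$th point carrying the color $\lambda_j$ and points of equal color being unordered.
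\end{corollary}

\begin{proof}
By~\cite[\S9]{Miller}, the orbits of $\zeta$-eigenspaces are indexed by these partitions. The space $E$ of type $\lambda$ has parameters $z_1,\dots,z_r$. A vector in it has $\lambda_j$ coordinates equal to each of $z_j,\zeta z_j,\dots,\zeta^{d-1}z_j$, in fixed positions, and its other coordinates vanish. It lies in $E^\circ$ when the $z_j^d$ are distinct and nonzero. The group $W(E)$ multiplies the $z_j$ by arbitrary $d$th roots of unity and permutes those with equal $\lambda_j$. So the numbers $z_j^d$ identify $E^\circ/W(E)$ with the stated configuration space.
\end{proof}

Among the exceptional Weyl groups with $\phi=1$, the only nonregular maximal eigenspaces of dimension at least $2$ occur for $E_7$ with $\zeta$ of order $4$, where $W(E)=G_8$; see the tables in~\cite{Miller}. There Theorem~\ref{Thm:Centralizer} says that $B_\bw$ is the ordinary braid group on three strands.

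\begin{thebibliography}{99}

\bibitem{BessisCyclic} D. Bessis, \emph{Garside categories, periodic loops and cyclic sets}, arXiv:math/0610778.

\bibitem{Bessis} D. Bessis, \emph{Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. (2) \textbf{181} (2015), 809--904.

\bibitem{BDM} D. Bessis, F. Digne and J. Michel, \emph{Springer theory in braid groups and the Birman--Ko--Lee monoid}, Pacific J. Math. \textbf{205} (2002), 287--309.

\bibitem{BDR} C. Bonnaf\'e, O. Dudas and R. Rouquier, \emph{Translation by the full twist and Deligne--Lusztig varieties}, arXiv:1810.09403.

\bibitem{Bridgeland} T. Bridgeland, \emph{Stability conditions on triangulated categories}, Ann. of Math. (2) \textbf{166} (2007), 317--345.

\bibitem{BMM} M. Brou\'e, G. Malle and J. Michel, \emph{Split spetses for primitive reflection groups}, Ast\'erisque \textbf{359} (2014).

\bibitem{BM} M. Brou\'e and J. Michel, \emph{Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees}, in: Finite reductive groups (Luminy, 1994), Progr. Math. \textbf{141}, Birkh\"auser, 1997, 73--139.

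\bibitem{Deligne} P. Deligne, \emph{Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent. Math. \textbf{17} (1972), 273--302.

\bibitem{DM06} F. Digne and J. Michel, \emph{Endomorphisms of Deligne--Lusztig varieties}, Nagoya Math. J. \textbf{183} (2006), 35--103.

\bibitem{DM14} F. Digne and J. Michel, \emph{Parabolic Deligne--Lusztig varieties}, Adv. Math. \textbf{257} (2014), 136--218.

\bibitem{Eteve} A. Eteve, \emph{On the Brou\'e--Digne--Michel conjectures: disjointness of the cohomology groups}, arXiv:2611.16017.

\bibitem{Garnier} O. Garnier, \emph{Regular theory in complex braid groups}, arXiv:2205.06383.

\bibitem{GHLY} O. Garnier, E. Heng, A. Licata and O. Yacobi, \emph{Normalisers of parabolic subgroups of Artin--Tits groups and Tits cone intersections}, preprint, 2025.

\bibitem{Haettel} T. Haettel, \emph{Lattices, injective metrics and the $K(\pi,1)$ conjecture}, arXiv:2109.07891.

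\bibitem{HeNie} X. He and S. Nie, \emph{Minimal length elements of finite Coxeter groups}, Duke Math. J. \textbf{161} (2012), 2945--2967.

\bibitem{Koonin} J. Koonin, \emph{Topology of eigenspace posets for unitary reflection groups}, arXiv:1208.1799.

\bibitem{LS} G. I. Lehrer and T. A. Springer, \emph{Reflection subquotients of unitary reflection groups}, Canad. J. Math. \textbf{51} (1999), 1175--1193.

\bibitem{LT} G. I. Lehrer and D. E. Taylor, \emph{Unitary reflection groups}, Cambridge University Press, 2009.

\bibitem{Miller} A. R. Miller, \emph{Eigenspace arrangements of reflection groups}, arXiv:1208.1944.

\bibitem{Paris} L. Paris, \emph{Parabolic subgroups of Artin groups}, J. Algebra \textbf{196} (1997), 369--399.

\bibitem{Salvetti} M. Salvetti, \emph{Topology of the complement of real hyperplanes in $\CC^N$}, Invent. Math. \textbf{88} (1987), 603--618.

\bibitem{Springer} T. A. Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. \textbf{25} (1974), 159--198.

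\end{thebibliography}

\end{document}
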